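\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\T}{\mathbb T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\loc}{{\rm loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The optimal potential estimate for the $p$-Laplace system]{The optimal potential estimate for the $p$-Laplace system with data in divergence form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cianchi and Schwarzacher bounded solutions to the $p$-Laplace system with right-hand side $-\dv F$, pointwise, by a Wolff potential built from the $L^{p'}$ averages of $F$. We determine all the exponents that can replace $p'$. For $p\neq2$, the bound holds with $L^q$ averages if and only if
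\[
q>\max_{b>0}\Big(\frac1{p-1}\,\frac b{1+b}+\frac1{1+b^{p-1}}\Big),
\]
in every dimension and for any number of equations. In this range it also holds for very weak solutions. The main step is a Calder\'on--Zygmund estimate below the natural exponent, valid in the same optimal range, with a dimension-free constant.
\end{abstract}

\maketitle

\section{Introduction and main results}

We study pointwise bounds for solutions $u:\Omega\to\R^N$ to the system
\begin{equation}\label{sys}
-\dv(|\nabla u|^{p-2}\nabla u)=-\dv F\qquad\text{in }\Omega .
\end{equation}
Throughout, $\Omega\subset\R^n$ is open, $n\ge2$, $N\ge1$, $1<p<\infty$, and $F$ takes values in the space $\M=\R^{N\times n}$, endowed with the Euclidean norm. Primes denote H\"older conjugates of exponents, and $\mean f_E=\fint_Ef$ is the average of $f$ over $E$. A \emph{very weak solution} is a distributional solution in $W^{1,r}_\loc(\Omega)$ for some $r\ge\max\{1,p-1\}$.

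Cianchi and Schwarzacher \cite[Theorem 1.1]{CS} proved that, if $F\in L^{p'}_\loc(\Omega)$ and $u\in W^{1,p}_\loc(\Omega)$, then
\begin{equation}\label{CSest}
|u(x)|\le C\int_0^R\Big(\fint_{B_\rho(x)}|F|^{p'}\Big)^{\frac1p}d\rho+C\fint_{B_R(x)}|u| .
\end{equation}
This is an analogue of the Wolff potential estimates for measure data of \cite{KiM,KuM}. If $p=2$, linear theory gives \eqref{CSest} with the smaller $L^1$ averages of $F$. This gap is pointed out in \cite[Remark 1.3]{CS}, where it is traced to the open problem of data below the exponent $p'$. Our purpose is to find exactly how far that exponent can be lowered.

The problem of such data goes back to Iwaniec \cite{Iw}, who conjectured that $\int|\nabla u|^r\le C\int|F|^{r/(p-1)}$ for every $r>\max\{1,p-1\}$. Iwaniec and Sbordone \cite{IS} conjectured that, in the same range, very weak $p$-harmonic maps in $W^{1,r}_\loc$ have locally finite energy. Positive results for $r$ close to $p$ are due to \cite{IS} and to Lewis \cite{Le}; see also \cite{AP,BS,SS}, and \cite{KZ} for $p$ close to $2$. Both conjectures are false if $p\ne2$. Colombo and Tione \cite{CT} disproved the second one by means of staircase laminates governed by the function
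\[
G_p(b)=\frac b{1+b}+\frac{p-1}{1+b^{p-1}},\qquad b>0 .
\]
Set
\begin{equation}\label{rp}
r_p=\sup_{b>0}G_p(b),\qquad q_p=\frac{r_p}{p-1}.
\end{equation}
Schikorra \cite{Sc} showed that the first conjecture fails in the disc for $r<r_p$, and asked whether it holds for $r>r_p$.

One has $q_2=1$, and $1<q_p<p'$ if $p\neq2$. For instance, $q_3\approx1.045$, to be compared with $p'=1.5$, and $r_4=2+2/\sqrt3$. Our main result states that any exponent above $q_p$ can replace $p'$ in \eqref{CSest}. Recall that the truncated Wolff potential is
\[
\mathbf W^R_{\alpha,s}f(x)=\int_0^R\Big(\rho^{\alpha s}\fint_{B_\rho(x)}|f|\Big)^{\frac1{s-1}}\frac{d\rho}\rho .
\]

\begin{theorem}\label{main}
Let $q\in(q_p,p']$ and $r=q(p-1)$. Assume that $F\in L^q_\loc(\Omega)$ and that $u\in W^{1,r}_\loc(\Omega)$ is a very weak solution to \eqref{sys}. There exists $C=C(n,N,p,q)$ such that
\begin{equation}\label{mainosc}
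|u(x)|\le C\int_0^R\Big(\fint_{B_\rho(x)}|F-\mean F_{B_\rho(x)}|^q\Big)^{\frac1r}d\rho+C\fint_{B_R(x)}|u|
\end{equation}
for a.e.\ $x\in\Omega$ and every ball $B_R(x)\subset\Omega$. In particular,
\begin{equation}\label{mainW}
|u(x)|\le C\,\mathbf W^R_{\frac r{r+1},r+1}(|F|^q)(x)+C\fint_{B_R(x)}|u| .
\end{equation}
Every point $x$ at which the right-hand side of \eqref{mainosc} is finite for some $R$ is a Lebesgue point of $u$.
\end{theorem}

For $q=p'$, inequality \eqref{mainW} is \eqref{CSest}. By H\"older's inequality, the potential decreases when $q$ does, so the theorem improves \eqref{CSest} also for solutions of finite energy. The range of $q$ cannot be enlarged, not even by its endpoint.

\begin{theorem}\label{sharp}
Let $p\ne2$, $n\ge2$ and $N\ge1$. For every $\eps>0$ there exist a Lipschitz map $u$ and a bounded field $F$, solving \eqref{sys} in $\R^n$, such that $|u|=1$ near $0$ and
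\[
\int_0^1\Big(\fint_{B_\rho(0)}|F|^q\Big)^{\frac1{q(p-1)}}d\rho+\fint_{B_1(0)}|u|<\eps\qquad\text{for every }q\in(0,q_p].
\]
\end{theorem}

\begin{remark}
The direct analogue of the linear estimate would be \eqref{mainW} with $q=1$, whose potential is $\mathbf W^R_{1/p,p}F$. Since $q_p>1$ for $p\ne2$, that estimate holds only for $p=2$.
\end{remark}

Theorem \ref{main} rests on gradient bounds of independent interest. The first part of the next theorem gives an affirmative answer to Schikorra's question, with a cube in place of a ball.

\begin{theorem}\label{CZ}
{\rm(i)} Let $r_p<r<p$ and $q=r/(p-1)$. There exists $C=C(p,r)$ such that, if $Q\subset\R^n$ is a cube, $F\in L^q(Q)$, and $u\in W^{1,r}_0(Q)$ is a very weak solution to \eqref{sys} in $Q$, then
\begin{equation}\label{CZest}
\int_Q|\nabla u|^r\le C\int_Q|F|^q .
\end{equation}
{\rm(ii)} If $r>r_p$ and $F\in L^{p'}_\loc(\Omega)$, then every very weak solution in $W^{1,r}_\loc(\Omega)$ belongs to $W^{1,p}_\loc(\Omega)$.
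\end{theorem}

If $p\ne2$, then \eqref{CZest} fails for $\max\{1,p-1\}\le r\le r_p$ in every dimension; see Remark \ref{CZfail}. We do not address part (ii) at $r=r_p$, nor the existence and uniqueness of very weak solutions for a given $F\in L^q$.

One ingredient of the proof is the quasiconvexity of the Burkholder--\v Sver\'ak function, recently proved in the plane by Agazzi et al.\ \cite{A+}, after the symmetric case had been settled by Guerra \cite{Gu}. Extensions to higher dimensions are announced in \cite{A+}. Lemma \ref{burk} is the version that we need, and we give a proof of it. That proof, which differs from the one in \cite{A+}, uses an auxiliary equation whose solutions are trapped in a ball, in the spirit of Faraco and Sz\'ekelyhidi \cite{FS}. As in \cite{BM}, we then integrate the inequality over dilations, which here are anisotropic.

The new point is that the resulting inequality is not applied to the solution. It is applied to a pair of \emph{test fields}, obtained by solving a monotone system whose graph depends on the flux of the solution at each point. The graph is constructed explicitly in Lemma \ref{graph}, and the construction closes precisely when $r>r_p$.

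Theorems \ref{main} and \ref{CZ} are proved in Section 2, and Theorem \ref{sharp} in Section 3. Section 4 contains some consequences for the continuity of solutions.

\section{Proofs of Theorems \ref{main} and \ref{CZ}}

We write $A(\xi)=|\xi|^{p-2}\xi$ for $\xi\in\M$. The letters $c,C$ denote positive constants that may change from line to line. We begin with the properties of the critical exponent.

\begin{lemma}\label{expo}
One has $r_2=1$ and $q_p=r_{p'}$. If $p\ne2$, the supremum in \eqref{rp} is attained and $\max\{1,p-1\}<r_p<p$. If $p\ge2$ and $r_p<r<p$, then
\begin{equation}\label{thr}
\Big(\frac{p-r}r\Big)^p<\Big(\frac{r-p+1}{r-1}\Big)^{p-2}.
\end{equation}
\end{lemma}

\begin{proof}
The case $p=2$ is clear, since $G_2=1$. The identity $G_p(b)=(p-1)G_{p'}(b^{1-p})$ gives $q_p=r_{p'}$, and reduces the remaining assertions to $p>2$. In that case $G_p(0^+)=p-1$, $G_p'(0^+)=1$, $G_p(\infty)=1$ and $G_p<p$. Hence the supremum is attained at some $b$, and lies in $(p-1,p)$. With $h=b^{p/2}$, the equation $G_p'(b)=0$ reads $p-1=\frac{b+h^2}{h(1+b)}$. Consequently,
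\[
r_p=\frac{b(1+h)}{h(1+b)},\quad p-r_p=\frac{1+h}{1+b},\quad r_p-p+1=\frac{b-h}{1+b},\quad r_p-1=\frac{b-h}{h(1+b)} .
\]
At $r=r_p$, both sides of \eqref{thr} therefore equal $b^{p(p-2)/2}$. The left-hand side decreases in $r$, and the right-hand side increases.
\end{proof}

The next three lemmas concern fields on the torus $\T=\R^n/(2\mathbb Z)^n$ and the algebra behind them. The space $L^2(\T;\M)$ is the orthogonal sum of the space of gradients of periodic maps and the space of divergence-free fields. Let $\cU$ be either of these two spaces. We call a pair $(\zeta,\psi)$ \emph{admissible} if it is bounded, $\zeta\in\cU$ and $\psi\in\cU^\perp$.

Let $\cR=I-2P$, where $P$ is the orthogonal projection onto $\cU$. This is an isometric involution that commutes with translations, and $\Delta\cR=\pm(\Delta-2\nabla\dv)$. A bounded pair $(z-w,z+w)$ is admissible if and only if $w=\cR z$.

\begin{lemma}\label{trap}
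Let $\Gamma:\T\times\M\to\M$ be measurable in the first variable and $1$-Lipschitz in the second, with $\Gamma(x,z)=0$ for $|z|\ge1$. For every $\kappa\in(0,1)$ there exists a field $z$ such that
\[
\cR z=\kappa\,\Gamma(\cdot,z)\qquad\text{and}\qquad|z|\le1\quad\text{a.e.\ in }\T .
\]
\end{lemma}

\begin{proof}
Note that $|\Gamma|\le1$. The map $w\mapsto\kappa\Gamma(\cdot,\cR w)$ is a contraction of $L^2(\T;\M)$. Let $w$ be its fixed point and $z=\cR w$. We have to show that $|z|\le1$.

Assume first that $\Gamma$ is also Lipschitz in $x$. Then
\[
\|w(\cdot+h)-w\|_2\le\kappa\|w(\cdot+h)-w\|_2+C|h|,
\]
so that $w,z\in W^{1,2}(\T)$. The field $\varphi=(1-1/|z|)_+z$ belongs to $W^{1,2}(\T)$ and satisfies $|\nabla\varphi|^2\le\nabla z\cdot\nabla\varphi$. Hence
\[
\int_\T|\nabla\varphi|^2\le\int_\T\nabla z\cdot\nabla\varphi=\pm\int_\T(\nabla w\cdot\nabla\varphi-2\dv w\cdot\dv\varphi).
\]
The last integral vanishes, because $\nabla w=0$ a.e.\ on $\{|z|\ge1\}$ and $\nabla\varphi=0$ a.e.\ on $\{|z|\le1\}$. Thus $\varphi$ is constant. If it were not zero, then $|z|>1$ a.e., whence $w=0$ and $z=\cR w=0$, a contradiction.

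In general, let $\Gamma_j$ be mollifications of $\Gamma$ in $x$. They satisfy the same assumptions, and $g_j=\sup_{z}|\Gamma_j(\cdot,z)-\Gamma(\cdot,z)|$ tends to $0$ in $L^2(\T)$, by equicontinuity in $z$. The corresponding fixed points satisfy $(1-\kappa)\|w_j-w\|_2\le\|g_j\|_2$. Therefore the bound $|\cR w_j|\le1$ passes to the limit.
\end{proof}

On $\M\times\M$ consider the norm $\|(\zeta,\psi)\|=\frac12(|\zeta+\psi|+|\zeta-\psi|)$ and the continuous function
\[
S(\zeta,\psi)=\begin{cases}|\zeta+\psi|-\zeta\cdot\psi-1&\text{if }\|(\zeta,\psi)\|>1,\\0&\text{otherwise.}\end{cases}
\]
The sum $S+\zeta\cdot\psi$ is the Burkholder--\v Sver\'ak function. For $n=2$ and $N=1$, the next lemma is contained in \cite[Theorem 1]{A+}.

\begin{lemma}\label{burk}
If $(\zeta,\psi)$ is admissible, then $\int_\T S(\zeta,\psi)\ge0$.
\end{lemma}

\begin{proof}
Write $(\zeta,\psi)=(z-w,z+w)$ and $\alpha=1-|z|$. Then $S=|w|^2-\alpha^2$ where $|w|>\alpha$, and $S=0$ elsewhere. Set $\mu=w/\max\{|w|,\alpha\}$ where $w\ne0$, and $\mu=0$ where $w=0$. Lemma \ref{trap}, with $\Gamma(x,y)=(1-|y|)_+\mu(x)$, gives a field $\tilde z$ such that $s=1-|\tilde z|\ge0$ and $\cR\tilde z=\kappa s\mu$. Since $\cR$ is an isometry,
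\[
\int_\T(\alpha-s)^2\le\int_\T|z-\tilde z|^2=\int_\T|w-\kappa s\mu|^2\le\int_\T|w-s\mu|^2+C(1-\kappa),
\]
with $C$ independent of $\kappa$. It thus suffices to check that $|w-s\mu|^2-(\alpha-s)^2\le S$.

If $|w|\le\alpha$, then $w=\alpha\mu$, and the left-hand side is nonpositive. If $|w|>\alpha$ and $w\neq0$, it equals $|w|^2-\alpha^2-2s(|w|-\alpha)\le S$. If $w=0$ and $\alpha<0$, it equals $-(\alpha-s)^2\le-\alpha^2=S$.
\end{proof}

For $r_p<r<p$ we set
\[
\Phi(t)=\min\{t^p,t^r\},\qquad\Psi(t)=\max\{t^{p'},t^{r'}\}.
\]
Until the end of Lemma \ref{graph} we assume that $p\ge2$, and all constants depend only on $p$ and $r$. Let
\[
\gamma=r-p+1,\qquad\delta=p-r=1-\gamma,\qquad c_1=\frac1\delta-\frac1{p-1}=\frac{r-1}{\delta(p-1)},\qquad c_2=\frac\gamma{r(p-1)} .
\]
Thus $\gamma,\delta\in(0,1)$. We fix $\theta\in(0,r')$ and $k=c_1\theta^{p-1}$ in such a way that
\begin{equation}\label{choice}
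c_1\theta>1\qquad\text{and}\qquad k>c_2(\delta/\gamma)^{p-1}.
\end{equation}
This is possible because both inequalities hold at $\theta=r'$. There, the first one reads $r>\delta(p-1)$, and the second one is exactly \eqref{thr}.

Define
\[
V(\zeta,\psi)=-\zeta\cdot\psi+\int_0^\infty S(t^{-\gamma}\zeta,t^{1-r}\psi)\,t^{r-1}\,dt .
\]
The norm $\|\cdot\|$ is even in each of its two arguments. Hence, for $(\zeta,\psi)\neq0$, the function $t\mapsto\|(t^{-\gamma}\zeta,t^{1-r}\psi)\|$ decreases strictly from $\infty$ to $0$. The point $T$ where it equals $1$ will be called the \emph{level} of $(\zeta,\psi)$. Then
\begin{equation}\label{Vform}
V(\zeta,\psi)=-\Big(1+\frac{T^\delta}\delta\Big)\zeta\cdot\psi+\int_0^T|t^{p-2}\zeta+\psi|\,dt-\frac{T^r}r .
\end{equation}
The function $V$ is continuous. By Lemma \ref{burk} and Fubini's theorem,
\begin{equation}\label{Vpos}
\int_\T V(\zeta,\psi)\ge0\qquad\text{for every admissible pair.}
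\end{equation}
Finally, for $\xi\in\M$ set
\[
\Pi_\xi(\zeta,\psi)=V(\zeta,\psi)+\psi\cdot\xi-k\,\zeta\cdot A(\xi).
\]
The following lemma is the core of the argument.

\begin{lemma}\label{graph}
There exists $c=c(p,r)>0$ with the following property. Let $\xi\ne0$ and $T_*>\max\{\theta,\delta/\gamma\}|\xi|$. Then there is a $1$-Lipschitz map $\Gamma_\xi:\M\to\M$, vanishing for $|z|\ge1$, such that
\begin{equation}\label{goal}
\Pi_\xi(\zeta,\psi)\le-c\,\Phi(|\xi|)-c\,\Psi(|\psi|)
\end{equation}
whenever $\zeta=T_*^\gamma(z-\Gamma_\xi(z))$ and $\psi=T_*^{r-1}(z+\Gamma_\xi(z))$ with $|z|\le1$.
\end{lemma}

\begin{proof}
\emph{Step 1: a monotone set.} Write $\rho=|\xi|$, $e=\xi/\rho$, $\beta=k\rho^{p-1}$ and $\sigma=\beta/\rho$. Define $T_0,T_1>0$ by
\[
T_0^{r-1}+c_1T_0^{p-1}=\beta,\qquad T_1=\delta\rho/\gamma .
\]
Note that $T_0<\theta\rho$. Let $\mathcal C$ be the set of pairs $(X,Y)$ such that $X=T^\gamma$ for some $T\ge T_0$, and
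\[
\begin{cases}
Y=\min\{T^{r-1},\sigma X\}&\text{if }T<T_1,\\
\min\{T^{r-1},\sigma X\}\le Y\le T^{r-1}&\text{if }T=T_1,\\
Y=T^{r-1}&\text{if }T>T_1.
\end{cases}
\]
If $T\le\theta\rho$, then $T^{r-1}/X=T^{p-2}<\sigma$ by \eqref{choice}. Hence
\begin{equation}\label{low}
Y=T^{r-1}<\sigma X\qquad\text{for }T_0\le T\le\theta\rho .
\end{equation}
Thus $\mathcal C$ is a connected curve starting at $(X_0,Y_0)=(T_0^\gamma,T_0^{r-1})$, along which both coordinates are nondecreasing. Set
\[
\Sigma_1=\{(X\omega,Y\omega):(X,Y)\in\mathcal C,\ \omega\in\M,\ |\omega|=1\},\qquad Z=(X_0e,-Y_0e).
\]
Let $\Sigma_0$ be the union of the segments joining $Z$ to the points $(X_0\omega,Y_0\omega)$, $|\omega|=1$, and let $\Sigma=\Sigma_0\cup\Sigma_1$.

For $U=(\zeta,\psi)$ and $\tilde U=(\tilde\zeta,\tilde\psi)$ write $[U,\tilde U]=(\zeta-\tilde\zeta)\cdot(\psi-\tilde\psi)$. We claim that $[U,\tilde U]\ge0$ on $\Sigma\times\Sigma$. For two points of $\Sigma_1$, this quantity equals
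\[
(X-\tilde X)(Y-\tilde Y)+(X\tilde Y+\tilde XY)(1-\omega\cdot\tilde\omega)\ge0 .
\]
Next, $[Z,(X\omega,Y\omega)]$ is affine in $\omega\cdot e$, with the values $(X\mp X_0)(Y\pm Y_0)\ge0$ at $\omega\cdot e=\pm1$. It vanishes if $(X,Y)=(X_0,Y_0)$. Consequently, for any fixed $\tilde U$, the function $[\,\cdot\,,\tilde U]$ is affine along each segment of $\Sigma_0$. Using this fact in each of the two arguments proves the claim.

In Steps 2--4 we show that \eqref{goal} holds on $\Sigma$. A point of $\Sigma_1$ has level $T$, so \eqref{Vform} gives
\begin{equation}\label{rad}
\Pi_\xi(X\omega,Y\omega)\le-XY+\max\{\pi_+,\pi_-\},\qquad\pi_\pm=c_2T^r-\frac\gamma\delta TY\pm\rho(Y-\sigma X).
\end{equation}
We shall use the identities
\begin{align}
\pi_+&=X(c_2T^{p-1}-\beta)+\frac\gamma\delta\,Y(T_1-T),\label{pip}\\
\pi_-&=X(\beta-c_1T^{p-1})-Y\Big(\rho-\frac T{r'}\Big)\qquad\text{if }Y=T^{r-1}.\label{pim}
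\end{align}
The second one holds because $c_2-\gamma/\delta=1/r'-c_1$. Moreover, $X\ge Y^{\gamma/(r-1)}$ and $\gamma/(r-1)\le1/(p-1)$, whence
\begin{equation}\label{Psi}
\Psi(Y)=Y^{p'}\le XY\ \text{ if }Y\le1,\qquad\Psi(Y)=Y^{r'}\le T^r\ \text{ if }Y\ge1 .
\end{equation}

\emph{Step 2: the points of $\Sigma_1$ with $T\ge\theta\rho$.} The second inequality in \eqref{choice} says that $c_2T_1^{p-1}<\beta$. We record four facts.

(a) If $Y=T^{r-1}$, then $\pi_-<0$. Indeed, $\pi_-/X=\beta-(\gamma/\delta-c_2)T^{p-1}-\rho T^{p-2}$ decreases in $T$, and it is negative at $T=\theta\rho$ by \eqref{pim}.

(b) If $T=T_1$, then $\pi_+<0$, by \eqref{pip}.

(c) If $T>T_1$, then $\pi_+<0$. Indeed, $\pi_+/X=(c_2-\gamma/\delta)T^{p-1}+\rho T^{p-2}-\beta$. This expression is negative at $T_1$. For $T\geq T_1$ we have $\rho\le\gamma T/\delta$, so its derivative is at most $(\gamma/r-\gamma/\delta)T^{p-2}<0$.

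(d) If $Y=\sigma X$ and $T\le T_1$, then
\[
\pi_+=\pi_-=XT\Big(c_2T^{p-2}-\frac\gamma\delta\sigma\Big)\le\frac{XT}{T_1}(c_2T_1^{p-1}-\beta)<0 .
\]

It follows that $\max\{\pi_+,\pi_-\}<0$. For $T>T_1$ use (a) and (c). Let $T\le T_1$. If $Y<\sigma X$, then $Y=T^{r-1}$ and $\pi_+<\pi_-$, so (a) applies. If $Y>\sigma X$, then $T=T_1$ and $\pi_-<\pi_+$, so (b) applies. The remaining case is (d).

The ratio $\max\{\pi_+,\pi_-\}/T^r$, and the part of $\mathcal C$ under consideration, are invariant under the scaling $(\rho,T,X,Y)\mapsto(s\rho,sT,s^\gamma X,s^{r-1}Y)$. The ratio is continuous, and tends to $c_2-\gamma/\delta<0$ as $T/\rho\to\infty$. By compactness it is bounded above by a negative constant. Thus $\Pi_\xi\le-XY-cT^r$, and \eqref{goal} follows from \eqref{Psi} and $T\ge\theta\rho$.

\emph{Step 3: the points of $\Sigma_1$ with $T_0\le T\le\theta\rho$.} By \eqref{low}, \eqref{rad} and \eqref{pim},
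\begin{equation}\label{mid}
\Pi_\xi\le-X(Y+c_1T^{p-1}-\beta)-Y\Big(\rho-\frac T{r'}\Big).
\end{equation}
The first parenthesis is nonnegative and vanishes at $T_0$. The second is at least $(1-\theta/r')\rho$. By the definition of $T_0$, either $Y_0\ge\beta/2$ or $T_0\ge c\rho$. Hence
\[
Y\rho\ge Y_0\rho\ge c\,\Phi(\rho).
\]
If $Y\ge1$, then $\Psi(Y)=YT\le\theta Y\rho$. If $Y\le\min\{1,2\beta\}$, then $\Psi(Y)=Y^{p'}\le CY\rho$. If $2\beta<Y<1$, the first term in \eqref{mid} is at most $-XY/2\le-\Psi(Y)/2$. In all cases \eqref{goal} holds.

\emph{Step 4: the points of $\Sigma_0$.} These have the form
\[
\zeta=X_0((1-s)\omega+se),\qquad\psi=Y_0((1-s)\omega-se),\qquad s\in[0,1].
\]
Their level is $T_0$, and $\zeta\cdot\psi=X_0Y_0(1-2s)$. By \eqref{Vform}, $\Pi_\xi$ is therefore convex in $s$. Since $X_0t^{p-2}\le Y_0$ for $t\le T_0$, formula \eqref{Vform} also gives
\[
\Pi_\xi(Z)=X_0(Y_0+c_1T_0^{p-1}-\beta)-Y_0\Big(\rho-\frac{T_0}{r'}\Big)=-Y_0\Big(\rho-\frac{T_0}{r'}\Big).
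\]
By \eqref{mid}, the same quantity bounds $\Pi_\xi$ at $s=0$. Hence $\Pi_\xi\le-cY_0\rho$ on $\Sigma_0$. As $|\psi|\le Y_0\le\beta$, the bounds of Step 3 yield \eqref{goal}.

\emph{Step 5: the map $\Gamma_\xi$.} We use Minty's parametrization of monotone sets. To each point of $\Sigma$ of level at most $T_*$ associate
\[
z=\tfrac12(T_*^{-\gamma}\zeta+T_*^{1-r}\psi),\qquad w=\tfrac12(T_*^{1-r}\psi-T_*^{-\gamma}\zeta).
\]
By Step 1, any two such points satisfy $|w-\tilde w|\le|z-\tilde z|$. Set $\alpha=\frac12(T_*^{-\gamma}X_0+T_*^{1-r}Y_0)$. As the point ranges in $\Sigma_1$, the value $z$ fills the shell $\{\alpha\le|z|\le1\}$, and $w=0$ where $|z|=1$, because $T_*>T_1$. The value of $z$ at $Z$ has modulus less than $\alpha$, so the segments of $\Sigma_0$ fill the ball $\{|z|\le\alpha\}$. Thus $w$ is a $1$-Lipschitz function of $z$ on the closed unit ball, vanishing on its boundary. Its extension by zero is the required map.
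\end{proof}

We return to arbitrary $p\in(1,\infty)$. From now on, in this section, $r_p<r<p$ and $q=r/(p-1)$. For $\lambda>0$ set
\[
\Phi_\lambda(t)=\lambda^p\Phi(t/\lambda)=\min\{t^p,\lambda^{p-r}t^r\}.
\]
Then $\Phi_\lambda(st)\le\max\{s^p,s^r\}\Phi_\lambda(t)$. Also, $\Phi_\lambda$ is comparable, uniformly in $\lambda$, to the convex function $t\mapsto\int_0^t\Phi_\lambda(s)\,ds/s$.

\begin{proposition}\label{global}
Under the assumptions of Theorem \ref{CZ}\,{\rm(i)}, there exists $C=C(p,r)$ such that
\[
\int_Q\Phi_\lambda(|\nabla u|)\le C\int_Q\Phi_\lambda\big(|F|^{\frac1{p-1}}\big)\qquad\text{for every }\lambda>0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $p\ge2$, and let $(E,H)$ be admissible. We claim that
\begin{equation}\label{tor}
\int_\T\Phi(|E|)\le C\int_\T\Phi(|E-A^{-1}(H)|).
\end{equation}
Set $E_0=A^{-1}(H)$, and fix $T_*>\max\{\theta,\delta/\gamma\}(\|E_0\|_\infty+1)$. Given $\eps\in(0,1)$, choose a measurable field $\xi$ with finitely many values, all different from zero, such that $|\xi-E_0|\le\eps$. Apply Lemma \ref{trap} with $\Gamma(x,\cdot)=\Gamma_{\xi(x)}$. The pair
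\[
\zeta=T_*^\gamma(z-\kappa\Gamma(\cdot,z)),\qquad\psi=T_*^{r-1}(z+\kappa\Gamma(\cdot,z))
\]
is admissible, and bounded independently of $\eps$ and $\kappa$. By \eqref{Vpos} and orthogonality,
\[
0\le\int_\T V(\zeta,\psi)+\psi\cdot E-k\zeta\cdot H=\int_\T\Pi_\xi(\zeta,\psi)+\psi\cdot(E-\xi)+k\zeta\cdot(A(\xi)-H).
\]
By uniform continuity, \eqref{goal} holds for this pair up to an error that tends uniformly to zero as $\kappa\to1$. Young's inequality, with the exponents $p$ and $r$, gives
\[
|\psi||E-\xi|\le c\,\Psi(|\psi|)+C\,\Phi(|E-\xi|),
\]
where $c$ is the constant in \eqref{goal}. Letting $\kappa\to1$ and then $\eps\to0$, we obtain $\int\Phi(|E_0|)\le C\int\Phi(|E-E_0|)$. This implies \eqref{tor}.

\emph{Step 2.} Let $1<p<\infty$, let $E\in L^r(\T)$ be the gradient of a periodic map, and let $H\in L^q(\T)$ be divergence-free. Then
\begin{equation}\label{tor2}
\int_\T\Phi(|E|)\le C\int_\T\Phi\big(|A(E)-H|^{\frac1{p-1}}\big).
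\end{equation}
Indeed, by mollification we may assume that $E$ and $H$ are bounded. If $p\ge2$, use \eqref{tor} and the inequality $|E-A^{-1}(H)|^{p-1}\le C|A(E)-H|$. If $p<2$, then $r_{p'}<q<p'$ by Lemma \ref{expo}. Apply Step 1 with $(p',q)$ in place of $(p,r)$, to the pair $(H,E)$, with $\cU$ the space of divergence-free fields. This gives
\[
\int_\T\Phi\big(|H|^{\frac1{p-1}}\big)\le C\int_\T\Phi\big(|H-A(E)|^{\frac1{p-1}}\big),
\]
and \eqref{tor2} follows from $|E|^{p-1}\le|H|+|A(E)-H|$.

\emph{Step 3.} By scaling, we may take $Q=(0,1)^n$ and $\lambda=1$. Extend $u$ to a $2$-periodic map that is odd in each variable. Extend $H=A(\nabla u)-F$ periodically, so that its $j$-th column is even in $x_j$ and odd in the other variables. For a smooth periodic $\varphi$ we have $\int_\T H\cdot\nabla\varphi=2^n\int_QH\cdot\nabla\varphi_o$, where $\varphi_o$ is the part of $\varphi$ that is odd in each variable. Since $\varphi_o=0$ on $\partial Q$, this integral vanishes, so $H$ is divergence-free on $\T$. Apply \eqref{tor2} with $E=\nabla u$, and note that both integrands are even in each variable.
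\end{proof}

The next lemma localizes this estimate. Balls without a specified center are centered at $0$.

\begin{lemma}\label{cacc}
Let $F\in L^q(B_1)$, and let $u\in W^{1,r}(B_1)$ be a very weak solution in $B_1$. There exists $C=C(n,N,p,r)$ such that, for every $\lambda>0$,
\[
\int_{B_{1/2}}\Phi_\lambda(|u|)+\Phi_\lambda(|\nabla u|)\le C\Big(\int_{B_1}|u|\Big)^p+C\int_{B_1}\Phi_\lambda\big(|F|^{\frac1{p-1}}\big).
\]
\end{lemma}

\begin{proof}
Let $Q_s=(-s,s)^n$. By covering and scaling, it suffices to prove the inequality with $Q_1,Q_2$ in place of $B_{1/2},B_1$. Set
\[
I(s)=\int_{Q_s}\Phi_\lambda(|\nabla u|),\qquad J=\int_{Q_2}\Phi_\lambda\big(|F|^{\frac1{p-1}}\big),\qquad K=\Big(\int_{Q_2}|u|\Big)^p .
\]
These quantities are finite. Let $1\le t\le2$ and $0<\ell\le1$. Divide $Q_t$ into congruent cubes of side between $\ell/2$ and $\ell$. On each of them apply the Poincar\'e inequality for convex integrands, and bound the modulus of the mean of $u$ by $C\ell^{-n}K^{1/p}$. This gives
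\begin{equation}\label{interp}
\int_{Q_t}\Phi_\lambda(|u|)\le C\ell I(t)+C\ell^{-np}K .
\end{equation}

Let $1\le s<t\le2$. Take $\eta\in C_c^\infty(Q_t)$ with $0\le\eta\le1$, $\eta=1$ on $Q_s$ and $|\nabla\eta|\le C/(t-s)$. The map $\eta u$ solves \eqref{sys} in $Q_t$ with the datum $A(\nabla(\eta u))-A(\nabla u)+F$, which equals $F$ on $Q_s$. By Proposition \ref{global},
\[
I(s)\le C_0(I(t)-I(s))+\frac{C_0}{(t-s)^p}\int_{Q_t}\Phi_\lambda(|u|)+C_0J .
\]
Use \eqref{interp} with $\ell$ a small multiple of $(t-s)^p$, and add $C_0I(s)$ to both sides. We get
\[
I(s)\le\frac{C_0+1/2}{C_0+1}I(t)+\frac{CK}{(t-s)^{p+np^2}}+CJ .
\]
The iteration lemma \cite[Lemma 6.1]{Gi} yields $I(1)\le C(K+J)$. The bound for $u$ follows from \eqref{interp} with $t=\ell=1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{CZ}]
For (i), multiply the inequality of Proposition \ref{global} by $\lambda^{r-p}$ and let $\lambda\to0$. For (ii), we may assume that $r<p$. Let $\lambda\to\infty$ in Lemma \ref{cacc}, rescaled to an arbitrary ball compactly contained in $\Omega$. In both cases the monotone convergence theorem applies.
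\end{proof}

We now compare solutions with $p$-harmonic maps, using two known results.

The first is the $p$-harmonic approximation lemma \cite{DM} (see also \cite{DSV}). Given a ball $B$ and $L,\eps>0$, there exists $\nu>0$ with the following property. If $v\in W^{1,p}(B)$ satisfies $\int_B|\nabla v|^p\le L$ and
\[
\Big|\int_BA(\nabla v)\cdot\nabla\varphi\Big|\le\nu\|\nabla\varphi\|_\infty\qquad\text{for all }\varphi\in C_c^\infty(B),
\]
then there is a $p$-harmonic map $h\in W^{1,p}(B)$ with $\int_B|\nabla h|^p\le L$ and $\|v-h\|_{L^p(B)}\le\eps$.

The second is the bound $\sup_{B_{1/8}}|\nabla h|^p\le C\int_{B_{1/4}}|\nabla h|^p$ for $p$-harmonic maps $h\in W^{1,p}(B_{1/4})$ \cite{Uh,AF2}.

\begin{lemma}\label{comp}
There exists $C_1=C_1(n,N,p,r)$ such that for every $\eps>0$ there is $\nu_0\in(0,1)$ with the following property. If $u$ and $F$ are as in Lemma \ref{cacc}, with $\fint_{B_1}|u|\le1$ and $\fint_{B_1}|F|^q\le\nu_0$, then there is a $C_1$-Lipschitz map $h$ on $B_{1/8}$ such that $\int_{B_{1/8}}|u-h|\le\eps$.
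\end{lemma}

\begin{proof}
Define $\lambda>1$ by $\lambda^{p-r}\nu_0=1$. Let $g=\eta u$, where $\eta\in C_c^\infty(B_{1/2})$ equals $1$ on $B_{1/4}$. Lemma \ref{cacc} gives $\int_{\R^n}\Phi_\lambda(|\nabla g|)\le C$, with $C$ independent of $\nu_0$. Since $r\geq\max\{1,p-1\}$, it follows that
\[
\int_{\{|\nabla g|\le\lambda\}}|\nabla g|^p\le C,\qquad\int_{\{|\nabla g|>\lambda/2\}}|\nabla g|^s\le C\lambda^{s-p}\quad\text{for }s\in\{1,p-1\}.
\]
Let $O$ be the set where the Hardy--Littlewood maximal function of $|\nabla g|$ exceeds $\lambda$. By the weak type inequality,
\[
|O|\le\frac C\lambda\int_{\{|\nabla g|>\lambda/2\}}|\nabla g|\le C\lambda^{-p}.
\]
Lipschitz truncation \cite{AF1} provides a $C\lambda$-Lipschitz map $v$ that agrees with $g$ a.e.\ outside $O$. As $|\nabla g|\le\lambda$ a.e.\ outside $O$, we obtain
\[
\int_{\R^n}|\nabla v|^p\le C,\qquad\int_{\R^n}|\nabla v-\nabla g|\le C\lambda^{1-p},\qquad\int_{\R^n}|A(\nabla v)-A(\nabla g)|\le C\lambda^{-1}.
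\]
After adding a constant to $v$, Poincar\'e's inequality gives $\int_{B_{1/4}}|u-v|\le C\lambda^{1-p}$. Moreover, by \eqref{sys},
\[
\Big|\int A(\nabla v)\cdot\nabla\varphi\Big|\le C\big(\lambda^{-1}+\nu_0^{1/q}\big)\|\nabla\varphi\|_\infty\qquad\text{for }\varphi\in C_c^\infty(B_{1/4}).
\]
Since $\lambda\to\infty$ as $\nu_0\to0$, the two results recalled above complete the proof.
\end{proof}

For $u$ and $F$ as in Theorem \ref{main}, and a fixed $x\in\Omega$, set
\[
\cO(\rho)=\fint_{B_\rho(x)}|u-\mean u_{B_\rho(x)}|,\qquad D(\rho)=\rho\Big(\fint_{B_\rho(x)}|F-\mean F_{B_\rho(x)}|^q\Big)^{\frac1r}.
\]

\begin{lemma}\label{decay}
For every $\alpha\in(0,1)$ there exist $\tau\in(0,1/8)$ and $C$, depending only on $n,N,p,r,\alpha$, such that
\[
\cO(\tau\rho)\le\tau^\alpha\cO(\rho)+CD(\rho)\qquad\text{whenever }B_\rho(x)\Subset\Omega .
\]
\end{lemma}

\begin{proof}
Choose $\tau$, and then $\eps$, so that $2C_1\tau+2\eps/|B_\tau|\le\tau^\alpha$. Take $\nu_0$ from Lemma \ref{comp}, and let $m=\cO(\rho)+\nu_0^{-1/r}D(\rho)$. We may assume that $m>0$. The functions
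\[
\tilde u(y)=\frac{u(x+\rho y)-\mean u_{B_\rho(x)}}m,\qquad\tilde F(y)=\Big(\frac\rho m\Big)^{p-1}\big(F(x+\rho y)-\mean F_{B_\rho(x)}\big)
\]
satisfy the assumptions of that lemma. Hence $\cO(\tau\rho)\le2m\fint_{B_\tau}|\tilde u-h(0)|\le\tau^\alpha m$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
By H\"older's inequality it suffices to consider $q<p'$. Let $x$ and $R$ be such that the right-hand side of \eqref{mainosc} is finite. Apply Lemma \ref{decay} with $\alpha=1/2$ at the radii $\rho_j=\tau^jR/2$, $j\ge0$. Summing over $j$ and absorbing, we find
\[
\sum_j\cO(\rho_j)\le C\cO(\rho_0)+C\sum_jD(\rho_j).
\]
We have $D(\rho_j)\le CD(\rho)$ for $\rho\in(\rho_j,2\rho_j)$, and these intervals are disjoint. Therefore
\begin{equation}\label{sum}
\sum_j\cO(\rho_j)\le C\cO(R/2)+C\int_0^RD(\rho)\frac{d\rho}\rho<\infty .
\end{equation}
Since $|\mean u_{B_{\rho_{j+1}}(x)}-\mean u_{B_{\rho_j}(x)}|\le\tau^{-n}\cO(\rho_j)$, these averages converge to some $u^*(x)$, and
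\begin{equation}\label{fine}
|u^*(x)-\mean u_{B_{R/2}(x)}|\le C\cO(R/2)+C\int_0^RD(\rho)\frac{d\rho}\rho .
\end{equation}
By \eqref{sum}, $\cO(\rho_j)\to0$, and so $\fint_{B_\rho(x)}|u-u^*(x)|\to0$ as $\rho\to0$. Thus $x$ is a Lebesgue point of $u$. Inequality \eqref{mainosc} follows from \eqref{fine}, because $u^*=u$ a.e. Finally, \eqref{mainW} follows from $\|F-\mean F_B\|_{L^q(B)}\le2\|F\|_{L^q(B)}$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

We use the staircase laminates of \cite{CT,Sc}, a device introduced in \cite{Fa}. To reach the endpoint $q=q_p$, we move one family of their atoms slightly off the graph of $A$.

A laminate of finite order in $\R^{2\times2}$ is a probability measure obtained from a Dirac mass by finitely many splittings. Each splitting replaces an atom by two atoms with the same total mass and barycenter, whose difference has rank one. We need the following fact \cite[Lemma 3.2]{MS}, also recorded in \cite[Section 4]{CT}. Let $\sum_i\lambda_i\delta_{M_i}$ be such a laminate, with barycenter $M$, and let $U\subset\R^2$ be a polygon. For every small $\eps>0$ there is a Lipschitz map on $\overline U$ that equals $Mx$ on $\partial U$, is uniformly $\eps$-close to $Mx$, and has gradient $\eps$-close to $M_i$ on a set of measure $\lambda_i|U|$, for each $i$.

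In this section $p\neq2$, and $\nabla^\perp v=(\partial_2v,-\partial_1v)$.

\begin{lemma}\label{lam}
Let $U\subset\R^2$ be a polygon, $\xi\in\R^2\setminus\{0\}$ and $\eps_0>0$. There exist Lipschitz functions $u,v$ on $\overline U$ such that $u=\xi\cdot x$ and $v=0$ on $\partial U$, $|u-\xi\cdot x|\le\eps_0$ in $U$, and
\[
\int_U|A(\nabla u)-\nabla^\perp v|^{q_p}\le\eps_0 .
\]
\end{lemma}

\begin{proof}
Write $q=q_p>1$ and $r=r_p$, and let $G_p(b)=r$. By rotation and homogeneity we may take $\xi=(b,0)$. Identify $(X,Y)\in\R^2$ with the matrix $\operatorname{diag}(X,Y)$, so that horizontal and vertical directions have rank one. Where the gradient of $(u,v)$ equals this matrix, the integrand equals $f(X,Y)=\big||X|^{p-2}X-Y\big|^q$. The integrand is a continuous function of the gradient. It therefore suffices to find laminates of finite order with barycenter $(b,0)$ against which $f$ has arbitrarily small integral.

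Let $\eps\in(0,1)$, $a=(1-\eps)b^{p-1}$ and $\Lambda\in(1,2)$. Set
\[
t_j=\Lambda^j,\qquad P_j=(bt_j,-t_j^{p-1}),\qquad P_j^+=(bt_j,at_j^{p-1}).
\]
First split $(b,0)$ into $(b,b^{p-1})$, where $f=0$, and $P_0$. Then, for $j=0,\dots,J-1$, split $P_j$ into $(-t_j,-t_j^{p-1})$, where $f=0$, and $(bt_{j+1},-t_j^{p-1})$. Split the latter point into $P_{j+1}^+$ and $P_{j+1}$. The fraction of the mass of $P_j$ that reaches $P_{j+1}$ is
\[
m(\Lambda)=\frac{1+b}{1+b\Lambda}\cdot\frac{a+\Lambda^{1-p}}{a+1}.
\]
The fraction that reaches $P_{j+1}^+$ is at most $1-\Lambda^{1-p}\le(p-1)\log\Lambda$. We have $m(1)=1$ and
\[
-m'(1)=\frac b{1+b}+\frac{p-1}{1+a}\ge r+2c\eps
\]
for some $c=c(p)>0$. Fix $\Lambda$ so close to $1$ that $m(\Lambda)\le\Lambda^{-r-c\eps}$. Since $f(P^+_j)=C\eps^qt_j^r$ and $f(P_J)=Ct_J^r$, the integral of $f$ is at most
\[
C\eps^q\log\Lambda\sum_{j\ge0}\Lambda^{-c\eps j}+C\Lambda^{-c\eps J}\le C\eps^{q-1}+C\Lambda^{-c\eps J},
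\]
with $C=C(p)$. Choose $\eps$ small, and then $J$ large.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{sharp}]
Let $h\in(0,1/4)$ and $\eps_0\in(0,1)$. On $\R^2$ consider the function
\[
u_0(x)=\min\big\{1,(2-\max\{|x_1|,|x_2|\}/h)_+\big\}.
\]
It is affine on each of four trapezoids, and locally constant outside them. Modify $u_0$ on each trapezoid by Lemma \ref{lam}, call the result $u$, and set $v=0$ outside the trapezoids. Then $u$ and $v$ are Lipschitz and supported in $[-2h,2h]^2$, and $u$ solves \eqref{sys} with $F=A(\nabla u)-\nabla^\perp v$. Moreover,
\[
|u|\le2,\qquad u=1\ \text{ and }\ F=0\ \text{ in }(-h,h)^2,\qquad\int_{\R^2}|F|^{q_p}\le4\eps_0 .
\]
Regard $u$ and $F$ as functions on $\R^n$ that depend only on $(x_1,x_2)$, and complete them by zero components. Then $\fint_{B_1}|u|\le Ch^2$. Since $F=0$ in $B_h$, H\"older's inequality gives
\[
\int_0^1\Big(\fint_{B_\rho}|F|^q\Big)^{\frac1{q(p-1)}}d\rho\le C(h^{-n}\eps_0)^{1/r_p}\qquad\text{for }0<q\le q_p .
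\]
Choose $h$ small, and then $\eps_0$ small.
\end{proof}

\begin{remark}\label{CZfail}
The planar functions $u$ and $F$ just constructed also disprove \eqref{CZest} for $\max\{1,p-1\}\le r\le r_p$. Indeed, for fixed $h$, Poincar\'e's inequality bounds $\int|\nabla u|^r$ from below, whereas $\int|F|^q\to0$ as $\eps_0\to0$. For $r<r_p$ this recovers the result of \cite{Sc}.

For $n\geq3$, write $x=(x_1,x_2,y)$ and set $\chi_L(y)=\chi(y/L)$, where $\chi\ge0$ is a nonzero test function. The map $\chi_Lu$ solves \eqref{sys} with the datum $F_L=A(\nabla(\chi_Lu))-\chi_L^{p-1}\nabla^\perp v$. As $L\to\infty$, we have $F_L-\chi_L^{p-1}F\to0$ uniformly, and the supports have measure $O(L^{n-2})$. Hence the scale-invariant inequality \eqref{CZest} in dimension $n$ would imply the planar one for $u$ and $F$, with a constant independent of $\eps_0$.
\end{remark}

\section{Norm estimates}

We give two consequences for data that need not belong to $L^{p'}_\loc(\Omega)$. The symbol $L^{s,t}$ denotes a Lorentz space.

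\begin{theorem}\label{cont}
Let $q$, $r$, $F$ and $u$ be as in Theorem \ref{main}.

{\rm(i)} If $r<n$ and $F\in L^{\frac n{p-1},\frac1{p-1}}_\loc(\Omega)$, then $u$ has a continuous representative.

{\rm(ii)} Let $\alpha\in(0,1)$. If $\fint_{B_\rho(x)}|F-\mean F_{B_\rho(x)}|^q\le C\rho^{-(1-\alpha)r}$ for all balls $B_\rho(x)\Subset\Omega$, then $u\in C^{0,\alpha}_\loc(\Omega)$.
\end{theorem}

\begin{proof}
We may assume that $q<p'$.

(i) Let $\Omega'\Subset\Omega$, and let $g$ be the extension by zero of $|F|^q$ outside $\Omega'$. Then $g\in L^{n/r,1/r}(\R^n)$. Denote by $g^*$ its decreasing rearrangement, and set $g^{**}(s)=\fint_0^sg^*$. If $B_R(x)\subset\Omega'$, then
\[
\int_0^RD(\rho)\frac{d\rho}\rho\le C\int_0^{|B_R|}\big(s^{r/n}g^{**}(s)\big)^{\frac1r}\frac{ds}s .
\]
Since $n/r>1$, the right-hand side is finite, by Hardy's inequality for monotone functions. It therefore tends to $0$ with $R$, uniformly in $x$. Hence $D(\rho)\to0$ locally uniformly in $x$, and by Lemma \ref{decay} the same is true of $\cO(\rho)$. By \eqref{fine}, the continuous functions $x\mapsto\mean u_{B_{R/2}(x)}$ converge to $u^*$ locally uniformly as $R\to0$.

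(ii) Here $D(\rho)\le C\rho^\alpha$. Iterating Lemma \ref{decay}, with an exponent in $(\alpha,1)$, gives $\cO(\rho)\le C\rho^\alpha$ locally uniformly in $x$. The conclusion follows from Campanato's characterization of H\"older continuity.
\end{proof}

\begin{remark}
Under the Lorentz condition in (i), local boundedness was obtained in \cite[Theorem 3.1]{CS} for $p<n$. Part (i) applies whenever $r_p<n$, which includes $p=n$ and some $p>n$. Part (ii) with $q=p'$ is contained in the results of \cite[Section 3]{CS}.
\end{remark}

\end{document}
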